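\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gw}{\mathfrak w}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\Wev}{\mathcal W^{\mathrm{ev}}_\infty}
\newcommand{\Wsp}{\mathcal W^{\mathfrak{sp}}_\infty}
\newcommand{\Wso}{\mathcal W^{\mathfrak{so}_2}_\infty}
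\newcommand{\WX}{\mathcal W^{X,S,M}_\infty}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Def}{Def}

\title{Universal $2$-parameter vertex algebras for all nilpotents in types $B$, $C$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\pagestyle{plain}

\noindent ABSTRACT. Creutzig, Kovalchuk and Linshaw conjectured that the $\cW$-algebras of types $B$, $C$ and $D$ are quotients of universal $2$-parameter vertex algebras $\WX$, indexed by the multiplicities $M$ and the height differences $S$ of a partition. They constructed the case $\Wso$ of two equal parts. We construct $\WX$ for all $S$ and $M$, as a freely generated vertex algebra over a polynomial ring. Both predicted series of $\cW$-algebras, and their affine cosets with arbitrary orthosymplectic tails, are $1$-parameter quotients along explicit curves. After extension of scalars, $\WX$ is unique and is a glueing of copies of $\Wev$ and $\Wsp$. The conjectured bound on the weights of weak generators fails for large height differences, and we determine exactly when it holds.

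\section{Introduction}

Each of the $2$-parameter vertex algebras $\cW_\infty$, $\Wev$ and $\Wsp$ of \cite{Li,KL,CKL1} interpolates an infinite sequence of $\cW$-algebras, and has many affine cosets among its quotients. The first two are the main tool in the proof of the Gaiotto-Rap\v c\'ak trialities \cite{CL1,CL2}. Creutzig, Kovalchuk and Linshaw \cite{CKL2} conjectured that such an algebra exists for every family of classical nilpotents, and is a glueing of the basic ones.

Their main result \cite[Theorem 1.1]{CKL2} is the case $\Wso$, of type $\cW(1,2^3,3,4^3,\dots)$. Its proof starts from an explicit solution of the Jacobi identities in low weight, as does the later construction of the $\mathcal N=2$ algebra \cite{CKLSS}. That method treats one family at a time. The rectangular families in type $A$ were constructed in \cite{GRZ}. Here we treat all families in types $B$, $C$ and $D$, without computer calculation.

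\subsection{The conjectures}
Fix $X\in\{BD,C\}$ and sequences of positive integers $S=\{d_1,\dots,d_t\}$ and $M=\{m_0,\dots,m_t\}$. Let $\eta=1$ if $X=BD$ and $\eta=-1$ if $X=C$, and put
$$\delta_i=d_{i+1}+\dots+d_t,\qquad \eta_i=(-1)^{\delta_i}\eta,\qquad m=m_0+\dots+m_t.$$
Let $V_i$ be an $m_i$-dimensional space with a nondegenerate form, symmetric if $\eta_i=1$ and skew if $\eta_i=-1$. The existence of these forms is the parity condition of \cite{CKL2}. Let $G$ be the product of their isometry groups. Write $\End V_i=\fr k_i\oplus\fr p_i\oplus\C$, where $\fr k_i$ consists of the skew-adjoint operators and $\fr p_i$ of the traceless self-adjoint ones.

For $n\geq1$ put $n_i=n+\delta_i$ and $U_n=\bigoplus_iV_i\otimes\C^{n_i}$. This $\slt$-module has an invariant form of sign $\varepsilon=(-1)^{n-1}\eta$, and a nilpotent $f_n$ of type $(n_0^{m_0},\dots,n_t^{m_t})$. For a superspace $U$ with a form of sign $\varepsilon$, let $\g(U)$ be its orthosymplectic Lie superalgebra, with $(a|b)=\frac12\str(ab)$. We write $\cW^\psi(U,f)=\cW^k(\g(U),f)$, where $\psi=k+\sdim U-2\varepsilon$ is the shifted level. In weights at most $n$, the generators of $\cW^\psi(U_n,f_n)$ form the following $G$-modules:
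\begin{equation}\label{type}
\begin{gathered}
\fr k_i\ \text{ in weights }1,3,5,\dots,\qquad \fr p_i\oplus\C\ \text{ in weights }2,4,6,\dots,\\
V_i\otimes V_j\ \text{ in weights }1+\tfrac12(\delta_i-\delta_j)+\Z_{\geq0}\quad(i<j).
\end{gathered}
\end{equation}
Let $Y_i$ be the lowest copy of $V_{i-1}\otimes V_i$. It has weight $1+d_i/2$.

Conjectures 3.2 and 3.3 of \cite{CKL2} ask for a vertex algebra which
\begin{enumerate}
\item[(a)] is defined over a finite localization of a polynomial ring in two variables,
\item[(b)] is freely generated of type \eqref{type},
\item[(c)] has all $\cW^\psi(U_n,f_n)$ with $n\geq2$ as $1$-parameter quotients,
\item[(d)] is weakly generated in weights at most $3$ if $X=C$, and at most $4$ if $X=BD$,
\item[(e)] is a glueing of copies of $\Wev$ and $\Wsp$,
\item[(f)] classifies the vertex algebras satisfying (a)--(d).
\end{enumerate}
Note that $\g(U_n)$ is alternately orthogonal and symplectic. The cases $t=0$, $\fr p_0=0$ are $\Wev$ and $\Wsp$ themselves, and we exclude them from now on.

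\subsection{Main result}
Let $E$ be any superspace with a form of sign $\varepsilon$, and let $s=\sdim E$. Let $\cC^\psi(n,E)$ be the algebra of $\mathrm{OSp}(E)$-invariants in the coset of $\cW^\psi(U_n\oplus E,f_n)$ by its affine subalgebra of type $\g(E)$. For $E=0$ this is $\cW^\psi(U_n,f_n)$. The eight families of \cite{CKL2} are the cases where $\g(E)$ is orthogonal, symplectic or $\fr{osp}_{1|2a}$. A \emph{$1$-parameter quotient} will mean a quotient over the algebraic closure of the function field of a curve in the parameter space.

\begin{theorem}\label{main}
For all $X,S,M$ there is a simple vertex algebra $\cW=\WX$ over the polynomial ring $R=\C[\psi,\nu]$, with an action of $G$, which has the following properties.
\begin{enumerate}
\item It is freely generated of type \eqref{type}.
\item After inverting one polynomial, it is weakly generated by $Y_1,\dots,Y_t$ and the fields of weights $1$ and $2$.
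\item Let $n\geq2$, or $n=1$ and $S\neq\emptyset$. For every $E$, the algebra $\cC^\psi(n,E)$ is a $1$-parameter quotient of $\cW$ along the curve
\begin{equation}\label{curve}
(\nu-n)(\psi-m)=\varepsilon-\eta-s.
\end{equation}
\item Over a suitable field containing $R$, it is a conformal extension of the tensor product of $m_i$ copies of $\Wev$ for each orthogonal $V_i$ and $m_i/2$ copies of $\Wsp$ for each symplectic $V_i$. The two parameters of each copy are algebraically independent.
\item Let $\cV$ be a vertex algebra over a finitely generated $\C$-domain $R'$ of dimension two, with a strong generating set of type \eqref{type}, not necessarily minimal. Suppose that infinitely many of the $\cW^\psi(U_n,f_n)$ are $1$-parameter quotients of $\cV$. Then $\cV\cong\cW$ over a field containing both $R'$ and $R$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Statements (a), (b), (c) hold for all $X,S,M$, and (e), (f) hold after extension of scalars. Statement (d) can be achieved together with (c) if and only if all $d_i\leq4$ when $X=C$, and all $d_i\leq6$ when $X=BD$.
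\end{corollary}

\begin{proof}
Only the necessity of the bound does not follow from the theorem. Let $\zeta\in G$ act by $-1$ on $V_i,\dots,V_t$ and by $1$ on the other spaces. In $\cW^\psi(U_n,f_n)$ it fixes all fields of weight less than $1+d_i/2$, and it acts by $-1$ on $Y_i$. So those fields do not generate.
\end{proof}

For $X=BD$, $S=\emptyset$, $M=\{2\}$, part (5) identifies $\cW$ generically with $\Wso$. The classification of $\Wso$ in \cite{CKL2} assumes only the generating type, the symmetry and weak generation, and we do not reprove it. Such hypotheses do not suffice in general. For $M=\{1,1\}$, the $4$-parameter algebra $\Wev\otimes\Wev$ has a non-minimal generating set of type \eqref{type}. Theorem \ref{rigid} is a second uniqueness statement, which does not refer to quotients. We do not treat the GKO cosets of \cite{CKL2}, or the case $n=1$, $S=\emptyset$.

\subsection{Method and earlier work}
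We define $\cW$ by interpolating structure constants in odd $n$. The difficulty is to show that even $n$, and the cosets, give the same algebra. We do this by deformation theory. A classical $\cW$-algebra has a \emph{wedge algebra}, introduced by Bowcock and Watts \cite{BW}; see also \cite{FOT}. In our case it is a block version $\ga_\nu$ of Feigin's Lie algebras of complex size \cite{Fe}. The key step is the bound $\dim H^3(\ga_\nu)^G\leq2$, which explains why there are two parameters.

The relation between Feigin's algebras and $\cW_\infty$ is well known \cite{KM,GH}. The cohomology of a constant Hamiltonian operator was computed in \cite{Ge,DSK2}. For the cosets we interpolate in $\sdim E$, as in Deligne's categories \cite{De,Ze}, and take a 't Hooft limit, as in \cite{GG}.

\subsection{Organization}
Section \ref{sec:va} contains the facts we need on quantizations and $\cW$-algebras. Section \ref{sec:lie} treats $\ga_\nu$. In Section \ref{sec:main} we construct $\cW$ and prove parts (1) and (2) of Theorem \ref{main}. Part (3) is proved in Section \ref{sec:quot}, and parts (4) and (5) in Section \ref{sec:glue}.

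\section{Vertex algebras}\label{sec:va}

For vertex algebras over rings we follow \cite{Li}. When a reductive group acts, all choices are made equivariantly. The irreducible $\slt$-module of \emph{spin} $l$ has dimension $2l+1$.

\subsection{Quantizations and wedge algebras}\label{sec:wedge}
Let $F$ be a commutative $\C$-algebra. We consider graded Poisson vertex algebras $P=F[\partial^ju_a]$ with even generators of weights $\Delta_a\geq1$, finitely many in each weight. We require a Virasoro element such that $L_{-1}=\partial$, $L_0$ is the grading and $L_1P[1]=0$, and we take the $u_a$ quasi-primary. A \emph{quantization} of $P$ is a freely generated graded vertex algebra over $F[[\hbar]]$ whose brackets are divisible by $\hbar$, and whose reduction modulo $\hbar$, with the bracket $\hbar^{-1}[\cdot_\lambda\cdot]$, is $P$.

For a finitely supported tuple of functions $\theta=(\theta_a(z))$, put $u(\theta)=\int\sum_a\theta_au_a$. Expand the bracket by degree in $u$:
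$$\{u(\theta_1),u(\theta_2)\}=\int K\theta_1\cdot\theta_2+u([\theta_1,\theta_2])+\cdots.$$
By $\slt$-invariance, $K$ acts on the components of weight $\Delta$ as a constant matrix times $\partial^{2\Delta-1}$. Call $P$ \emph{nondegenerate} if these matrices are invertible.

The \emph{wedge algebra} $\gw$ consists of the polynomial tuples with $\deg\theta_a\leq2\Delta_a-2$. These are the $\slt$-finite tuples, so $\gw$ is closed under $[\cdot,\cdot]$. Since $K\gw=0$, the linear term of the Jacobi identity shows that $\gw$ is a Lie algebra. Each $u_a$ contributes a summand of spin $\Delta_a-1$.

Define a symmetric bidifferential operator $\beta$ by $\partial\beta(\theta_1,\theta_2)=K\theta_1\cdot\theta_2+\theta_1\cdot K\theta_2$. On $\gw$ it is a bilinear form, and this form determines $K$. The constant term of the Jacobi identity says that
\begin{equation}\label{Xi}
\sum_{\mathrm{cyc}}K\theta_1\cdot[\theta_2,\theta_3]=\partial\,\Xi(\theta_1,\theta_2,\theta_3)
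\end{equation}
for an alternating tridifferential operator $\Xi$. Taking $\theta_2,\theta_3\in\gw$ and $\theta_1$ arbitrary gives $\Xi=\beta(\theta_1,[\theta_2,\theta_3])$. So $\beta$ is an invariant form on $\gw$.

We will use the following \emph{generation principle}. If the modes of some quasi-primary fields generate $\gw$, then these fields generate $P$. Indeed, they generate all $u_a$ modulo nonlinear terms, and one inducts on the weight. By Nakayama's lemma, their lifts generate any quantization under $\partial$, normally ordered products and $\hbar^{-1}[\cdot_\lambda\cdot]$.

\subsection{Deformations}
Let $\Def(P)$ be the space of graded first-order deformations of the bracket, modulo changes of generators.

\begin{proposition}\label{def}
Let $F$ be a field and let $P$ be nondegenerate.
\begin{enumerate}
\item $\Def(P)$ embeds in the Lie algebra cohomology $H^3(\gw)$.
\item $P$ is determined up to isomorphism by $\gw$, with its form $\beta$ and its $\slt$-action.
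\end{enumerate}
\end{proposition}

\begin{proof}
We use the usual description of the deformation complex \cite{Ge,DSK2}. Let $\cA$ be the algebra in the $\partial^ju_a$ and odd variables $\partial^j\theta_a$, where $\theta_a$ has weight $1-\Delta_a$. We allow infinite sums in the part $\cA^i[w]$ of $\theta$-degree $i$ and weight $w$. The bracket is an element $\Pi\in\cA^2[1]/\partial\cA^2[0]$. It defines a differential $D$, the derivation commuting with $\partial$ such that $Du_a=\delta\Pi/\delta\theta_a$ and $D\theta_a=\delta\Pi/\delta u_a$. Then $\Def(P)$ is the middle term of the exact sequence
\begin{equation}\label{les}
H^2(\cA[1])\to H^2(\cA[1]/\partial\cA[0])\to H^3(\cA[0]).
\end{equation}

Grade by degree in $u$. The lowest term $D_0$ of $D$ sends $u$ to $K\theta$. It is a Koszul differential, which pairs the $\partial^ju_a$ with the $\partial^j\theta_a$ for $j\geq2\Delta_a-1$. So the closed ideal generated by these variables is acyclic for $D_0$. This ideal is $D$-stable and complete for the degree in $u$, hence acyclic for $D$. The quotient is the Chevalley-Eilenberg complex of $\gw$. Its cohomology has weight zero, because $L_0\in\gw$. This proves (1).

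For (2), let $\Pi$ and $\Pi'$ have the same wedge data, so that their constant terms agree. The lowest term of $\Pi-\Pi'$ is a $D_0$-cocycle of some degree $r\geq1$. Apply \eqref{les} to $D_0$, whose cohomology on $\cA$ lies in degree zero in $u$. For $r\geq2$ the cocycle is therefore exact. For $r=1$ its image in $H^3$ is the restriction of $\Xi-\Xi'$ to $\gw$, by \eqref{Xi}, so it is again exact. Thus it is removed by adding terms of degree $r+1$ to the generators. This process stabilizes in each weight.
\end{proof}

\begin{lemma}\label{versal}
Let $F$ be a field. Let $\cV(y)$ be a family of equivariant quantizations of brackets $\Pi(y)$, depending on formal parameters $y$. Suppose that $\Pi(0)$ and the derivatives $\partial_y\Pi(0)$ span the invariant part of $\Def(P)$, where $P$ has bracket $\Pi(0)$. Then every equivariant quantization of $P$ is obtained from $\cV(y)$ by a substitution $y=O(\hbar)$, $\hbar\mapsto\hbar+O(\hbar^2)$. The isomorphism is the identity modulo $\hbar$.
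\end{lemma}

\begin{proof}
Write the brackets $\hbar^{-1}[u_{a\,\lambda}u_b]$ of two quantizations in symmetrized normally ordered monomials, and suppose that they agree modulo $\hbar^r$. Then the normally ordered products agree modulo $\hbar^{r+1}$. By skew-symmetry and the Jacobi identity, the difference of the brackets at order $\hbar^r$ is an invariant first-order deformation of $P$. It can be removed by changing $y$ and the generators at order $\hbar^r$, and $\hbar$ at order $\hbar^{r+1}$. Now induct on $r$.
\end{proof}

\subsection{$\cW$-algebras}\label{sec:W}
Let $\g=\g(U)=\bigoplus_j\g_j$ be graded by the element $x$ of an $\slt$-triple $\{e,2x,f\}$. By \cite[Sections 2 and 4]{KW}, $\cW^\psi(U,f)$ is the space of degree zero cocycles of a complex $(C,d)$. The vertex superalgebra $C$ is freely generated by fields $J^v$ of weight $j+1$ ($v\in\g_{-j}$, $j\geq0$), fields $\Phi_v$ of weight $\frac12$ ($v\in\g_{1/2}$), and ghosts $\varphi^v$ of weight $j$ ($v\in\g_{-j}$, $j>0$). Up to signs, the nonzero brackets and the differential are
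\begin{gather*}
[J^v{}_\lambda J^w]=J^{[v,w]}+\lambda\,b(v,w),\qquad[J^v{}_\lambda\varphi^w]=\varphi^{[v,w]},\qquad[\Phi_{v\,\lambda}\Phi_w]=(f|[v,w]),\\
dJ^v=\varphi^{[f,v]}+\sum_\alpha\Big(b(v,w_\alpha)\partial\varphi^{w^\alpha}+\varphi^{w^\alpha}J^{[v,w_\alpha]}+\varphi^{w^\alpha}\Phi_{[v,w_\alpha]}\Big),\\
d\Phi_v=\varphi^{[f,v]},\qquad d\varphi^v=\tfrac12\sum_\alpha\varphi^{w^\alpha}\varphi^{[v,w_\alpha]}.
\end{gather*}
Here $w_\alpha$ and $w^\alpha$ are dual bases of $\g_{>0}$ and $\g_{<0}$, fields with labels out of range are zero, and
$$b(v,w)=\psi(v|w)-\tfrac12\sum_{-j\leq i\leq0}\str_{\g_i}(\ad v\ad w),\qquad v\in\g_{-j}.$$

Identify $C$ with a symmetric algebra by symmetrization. Give a generator of weight $\Delta$, and its derivatives, degree $\Delta-\frac12$. Then $d=d_0+d'$, where $d_0$ is the derivation induced by the surjection $\ad f:\g_{\leq1/2}\to\g_{<0}$, and $d'$ lowers the degree. A right inverse of $\ad f$ gives a projection $\pi:C\to\mathrm{Sym}(\C[\partial]\g^f)$ and a Koszul homotopy $H$, with $d_0H+Hd_0=1-\pi$. By the perturbation lemma, $\pi$ is bijective on the $\cW$-algebra, with inverse $\sum_j(-Hd')^j$. The elements
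\begin{equation}\label{gens}
W_a=\sum_{j\geq0}(-Hd')^jJ^a,\qquad a\in\g^f,
\end{equation}
generate freely over $\C[\psi]$, since $\pi$ is unitriangular on their monomials.

Put $\hbar=1/\psi$, and multiply each generator of weight $\Delta$ by $\hbar^\Delta$. Then $d$ is defined over $\C[\hbar]$, and all brackets are divisible by $\hbar$. The same holds for the rescaled $W_a$. In particular, a term of $[W_{a\,\lambda}W_b]$ of total order $j$ in $\lambda$ and $\partial$ has degree at most $j$ in $\psi$.

The limit $\hbar=0$ is the classical $\cW$-algebra \cite{DSK1}, which has the following description \cite{DS,DSKV}. For any graded complement $\fr s$ to $[f,\g]$, it is the algebra of differential polynomials in $\gamma\in\fr s$. A functional with variational derivative $\xi\in\fr s^*$ has the Hamiltonian vector field
\begin{equation}\label{ham}
[\partial+f+\gamma,\tilde\xi],
\end{equation}
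where $\tilde\xi\in\g$ is the unique lift of $\xi$ for which \eqref{ham} lies in $\fr s$.

At $\gamma=0$, this identifies $\ker K$ with the flat sections $e^{-z\ad f}a$, $a\in\g$. For two such sections, the linear term of the bracket is $\int(\gamma|[\tilde\xi_1,\tilde\xi_2])$, and $\beta=(\tilde\xi_1|\tilde\xi_2)$. So the wedge algebra is $\g$ with its form, as in \cite{BW}. The zero mode of $W_a$ corresponds to $a$.

Finally, suppose that $U=U'\oplus E$ and that $f$ vanishes on $E$. By \cite[Theorem 2.1]{KW}, the currents of $\g(E)$ have shifted level $\psi-m'$, where $m'$ is the number of Jordan blocks of $f$ on the even space $U'$.

\subsection{Reduction in stages}
We need a generic level case of reduction in stages. For the general conjectures and other cases, see \cite{CFLN,CKL1,GJ}.

\begin{lemma}\label{stages}
Let $U=U'\oplus U''$ be purely even, with $\g(U)$ simple, and let $f=f'+f''$ accordingly. Suppose that $f'$ has $m'$ Jordan blocks, all of size $n'$, and that no block of $f''$ is larger. Let $\cC'$ be the orbifold of the coset of $\cW^\psi(U,f')$ by $\g(U'')$. Over $\C((\hbar^{1/2}))$ there is a conformal homomorphism
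$$\cC'\otimes\cW^{\psi-m'}(U'',f'')\to\cW^{\tilde\psi}(U,f),\qquad\tilde\psi=\psi+O(1).$$
If $f''$ has at least three blocks of size one, then $\tilde\psi=\psi$.
\end{lemma}

\begin{proof}
Put $\fr l=\g(U'')$ and $\g^{e'}=\fr l\oplus\fr q$, with $\fr q\perp\fr l$. The moment map for $\fr l$ on $f'+\g^{e'}$ is the projection to $\fr l$. So the classical BRST cohomology for $(\fr l,f'')$ lies in degree zero, and consists of the differential polynomials on $f+\fr s$, where $\fr s=\fr l^{e''}\oplus\fr q$; see \cite{Ar1}. Hence the cohomology $\cV$ of the $\hbar$-adically completed BRST complex of $\cW^\psi(U,f')$ is a quantization of this algebra. It receives a conformal homomorphism from the stated tensor product.

The space $\fr s$ is a complement to $[f,\g]$. Only the summand $U'\otimes U''$ needs checking. There the claim is that $1,y,\dots,y^{n''-1}$ is a basis of $\C[z,y]/(z^{n'},y^{n''},z+y)$, which is true for $n''\leq n'$.

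A Hamiltonian vector field of the second reduction is one of the first reduction, corrected by a gauge transformation from $\fr l_{>0}\subset\fr s^\perp$. So it has the form \eqref{ham}. By uniqueness of the lift, $\cV/\hbar\cV$ is the classical $\cW$-algebra of $(\g,f)$. Now $H^3(\g)=\C$, and rescaling the bracket is a nontrivial deformation because it changes the central charge. Proposition \ref{def} and Lemma \ref{versal} give $\cV\cong\cW^{\tilde\psi}(U,f)$. For the last claim, compare the levels of the currents attached to the blocks of size one.
\end{proof}

\section{Lie algebras of complex size}\label{sec:lie}

\subsection{Definition and generators}
Let $\nu\in F$ and $\nu_i=\nu+\delta_i$. Let $\mathcal D=\bigoplus_j\mathcal D_j$ be the Weyl algebra over $F$ in variables $p,q$, graded by $\mathrm{eu}=p\partial_p+q\partial_q$. Put
$$B^{ij}=\mathcal D_{\delta_i-\delta_j}/\mathcal D_{\delta_i-\delta_j}(\mathrm{eu}+1-\nu_j),\qquad B=\bigoplus_{i,j}\Hom(V_j,V_i)\otimes B^{ij}.$$
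Composition makes $B$ an algebra. It contains $\slt$, spanned by $e=p\partial_q$, $f=q\partial_p$ and $x=\frac12(p\partial_p-q\partial_q)$. Let $\slt^{(i)}$ be the projection of $\slt$ to the $i$th diagonal block.

The algebra $B^{ii}$ is a central quotient of $U(\slt)$. Passing to symbols, one sees that $B^{ij}$ contains each spin $l\in\frac12|\delta_i-\delta_j|+\Z_{\geq0}$ once. The highest and lowest weight vectors are $p^a\partial_q^b$ and $q^a\partial_p^b$, where $a+b=2l$ and $a-b=\delta_i-\delta_j$.

Consider the anti-automorphism $p\mapsto\partial_q$, $q\mapsto-\partial_p$, $\partial_p\mapsto q$, $\partial_q\mapsto-p$. It fixes $\mathrm{eu}$, is $-1$ on $\slt$, and has square $(-1)^j$ on $\mathcal D_j$. Together with the adjoint for the forms on the $V_i$, it gives an anti-involution $*$ of $B$. Define
$$\ga=\ga_\nu=\{a\in B\mid a^*=-a\}.$$
Its $G\times\slt$-module structure is \eqref{type}, with weight $l+1$ read as spin $l$. We also write $Y_i$ for the corresponding summands of $\ga$. If $t=0$, we put $Y_0=\fr p_0\otimes\slt$.

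For $\nu=n\geq1$, let $B$ act on homogeneous polynomials of degrees $n_i-1$. This gives surjections $B\to\End U_n$ and $\ga_n\to\g(U_n)$. In block $(i,j)$ they kill exactly the spins $l>\frac12(n_i+n_j)-1$. Let $\mathrm{Tr}$ be the projection to spin zero followed by $\sum_i\nu_i\tr_{V_i}$. It interpolates the trace on $U_n$. So the \emph{trace form} $(a|b)=\frac12\mathrm{Tr}(ab)$ is invariant. It is nondegenerate when $F$ is a field and $\nu$ is transcendental, which here always means over $\Q$.

We use two $B$-modules of the form $\bV=\bigoplus_iV_i\otimes\mathrm{span}\{p^{\nu_i-1-c}q^c\}$.
\begin{enumerate}
\item[(i)] $F$ is a field and $c\in\xi+\Z$, for a fixed $\xi\notin\Q+\Q\nu$.
\item[(ii)] $c\in\Z$, modulo the terms with $c\geq0$. The $i$th summand is $V_i$ times the Verma module of lowest weight $\frac12(\nu_i+1)$.
\end{enumerate}

\begin{lemma}\label{fin}
Let $F$ be a domain and $\nu$ transcendental. In both cases $B$ is the algebra of all $\slt$-finite endomorphisms of $\bV$.
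\end{lemma}

\begin{proof}
An operator of weight $l$ in block $(i,j)$ which commutes with $e$ is a matrix times $p^a\partial_q^b$, where now $a$ or $b$ may be negative. If it generates a finite-dimensional module, then the central character $\pm\nu_i$ occurs in the tensor product of spin $l$ with a module of central character $\pm\nu_j$. This forces $2l\geq|\delta_i-\delta_j|$, that is, $a,b\geq0$.
\end{proof}

\begin{lemma}\label{gen}
Let $F$ be a field and $\nu\notin\Z_{\leq0}$. Then $B^{ij}B^{jk}=B^{ik}$ for all $i,j,k$, and $\ga$ is generated by the $\fr k_i$, the $\slt^{(i)}$ and the $Y_i$. If $\nu$ is transcendental, every bilinear form invariant under $\ga$ and $G$ is a multiple of the trace form.
\end{lemma}

\begin{proof}
The algebra $B^{ii}$ is simple if $\nu\notin\Z$. If $\nu=n$, its only proper nonzero ideal is the annihilator of $\C^{n_i}$ \cite{Di}. The nonzero ideal $B^{ij}B^{ji}$ does not annihilate $\C^{n_i}$, since $B\to\End U_n$ is onto. So it equals $B^{ii}$, and the first claim follows.

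Let $t\geq1$. Under $\slt^{(i-1)}\oplus\slt^{(i)}$, the space $Y_i$ generates the whole $(i-1,i)$ block of $\ga$. By the first claim, the bracket of this block with itself projects onto each of the two adjacent diagonal blocks. Bracketing again with $\slt^{(i-1)}$ or $\slt^{(i)}$ gives their parts of positive spin. The remaining blocks are iterated brackets of the blocks $(i-1,i)$.

Let $t=0$. We have $[\fr p_0,\fr p_0]=\fr k_0$ and $[\fr p_0,\fr k_0]=\fr p_0$. So the identity $[A\otimes e,A'\otimes e^l]=[A,A']\otimes e^{l+1}$ gives all the traceless summands. The scalar ones then come from $[A\otimes u,A\otimes v]=A^2\otimes[u,v]$, with $A\in\fr p_0$, $\tr A^2\neq0$ and $u\in\slt$.

An invariant form is $(Ta|b)$, where $T$ commutes with $G$ and $\ad\ga$. Thus $Te=\sum_i\lambda_ie^{(i)}$. This element commutes with all highest weight vectors, so the $\lambda_i$ have a common value $\lambda$. Then $T-\lambda$ kills $[\slt,\ga]$. Its image lies in $\bigoplus_i\fr k_i$ and commutes with $[\slt,\ga]$, so it is zero.
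\end{proof}

\subsection{Cohomology}
In this subsection $F$ is an algebraically closed field and $\nu$ is transcendental. Take $\bV$ as in (i). Let $\mathcal E\subset\End\bV$ be the span of the operators which are homogeneous for $\ad x$.

\begin{proposition}\label{scalar}
Let $c$ be a $G$-invariant $2$-cocycle of $\ga$ of weight zero, with values in $\ga$. As a cocycle with values in $\mathcal E$, it is cohomologous to one with scalar values.
\end{proposition}

\begin{proof}
Choose orthonormal or symplectic bases of the $V_i$. Let $I$ be their union, and let $\iota\mapsto\bar\iota$ be the pairing of basis vectors. Let $\Gamma\subset G$ be the group of sign changes of the orthonormal vectors. All cochains below are $\Gamma$-invariant of weight zero.

The diagonal elements of $B$ of weight zero are the polynomial functions on $\Sigma=I\times F$. On them $*$ acts by $\sigma(\iota,z)=(\bar\iota,-z)$. Write $\ga=\h\oplus\fr r$, where $\h$ consists of the odd functions and $\fr r$ has zero diagonal part. For $u\in\Sigma$, let $\chi_u,\chi_u',\chi_u''\in\h^*$ be the value and the first two derivatives at $u$. In $B$, the $(\iota,\kappa)$ entry of a given weight $a$ is free of rank one over $F[x]$. It is the ring of functions on the line of pairs $(u,v)=((\iota,z+a),(\kappa,z))$, and $\h$ acts on it by $\chi_u-\chi_v$.

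The monomial basis of $\bV$ is an infinite subset $\Omega\subset\Sigma$ with $\Omega\cap\sigma\Omega=\emptyset$. So the $\chi_u,\chi'_u,\chi''_u$ with $u\in\Omega$ are linearly independent. So are the matrix entries $a\mapsto a_{uv}$ on $\ga$. Put $\alpha_{uv}=\chi'_u-\chi'_v$.

We use two elementary facts. First, the simplicial complex of tuples of distinct elements of an infinite set is acyclic, since each cycle bounds a cone. Second, let $\h$ act on the functions on an affine space $Z$ through a polynomial map $\phi:Z\to\h^*$. Suppose that $\phi^{-1}(\chi)$ is finite, and that $\phi$ is an immersion at each point $y$ of it, with conormal space $N_y\subset\h$. Then the Koszul complex gives
\begin{equation}\label{koszul}
H^j\big(\h,\Hom(\mathcal O(Z),F_\chi)\big)=\bigoplus_y(\Lambda^jN_y)^*.
\end{equation}
Here a form $\mu$ on $\h$, times evaluation at $y$, has class $\mu|_{N_y}$.

We apply this to the lines of $\fr r$ and the planes of $\Lambda^2\fr r$, taking $\Gamma$ into account. As characters of $\h\times\Gamma$, two of the $\chi_u$ cancel only if the points are exchanged by $\sigma$. So for $u\neq v$ in $\Omega$, the only point of $\fr r$ over $\chi_u-\chi_v$ is $(u,v)$, up to $*$. Similarly, the only points of $\Lambda^2\fr r$ are $((u,w),(w,v))$ with $w\in\Omega\setminus\{u,v\}$. No point of $\fr r$ lies over the trivial character.

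\emph{Step 1: the restriction to $\h\times\h$.} Since $H^2(\h,F_\chi)=0$ for $\chi\neq0$, we may subtract a coboundary and assume that $c(\h,\h)$ is diagonal. The diagonal entries $\omega_u$ are unchanged. As the original cocycle has values in $\ga$, they extend polynomially to all $u\in\Sigma$, and $\omega_{\sigma u}=-\omega_u$. The cocycle identity on $\h\times\h\times\fr r$ and \eqref{koszul} give
\begin{equation}\label{omega}
(\omega_u-\omega_v)\wedge\alpha_{uv}=0
\end{equation}
for $u,v\in\Omega$. By density this holds at every point of every line.

Take $u=(\iota,a+z)$ and $v=(\bar\iota,z-a)$ with $a\in\Z_{>0}$. The first-order term in $z$ gives $\omega_u\wedge\chi''_u=0$ at $u=(\iota,a)$, hence at all $u$. So $\omega_u=\chi''_u\wedge\gamma_u$ for $u\in\Omega$. By \eqref{omega}, $\gamma_u$ lies in the span of $\chi''_u,\chi''_v,\alpha_{uv}$ for each $v\neq u$. Two choices of $v$ show that $\gamma_u\in F\chi''_u$. Hence $c(\h,\h)=0$.

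\emph{Step 2: the restriction to $\h\times\fr r$.} By \eqref{koszul} we may now assume that $c(h,a)_{uv}=\mu_{uv}(h)a_{uv}$, with zero diagonal entries. The cocycle identity on $\h\times\fr r\times\fr r$ and \eqref{koszul} give
\begin{equation}\label{mu}
\mu_{uw}+\mu_{wv}-\mu_{uv}\in F\alpha_{uw}+F\alpha_{wv}
\end{equation}
for distinct $u,w,v$. Coboundaries allow us to change $\mu_{uv}$ by $\lambda_u-\lambda_v$, with $\lambda_u\in\h^*$, and by multiples of $\alpha_{uv}$.

Modulo the span of all the $\alpha_{uv}$, equation \eqref{mu} is the simplicial cocycle condition. So we may assume that $\mu_{uv}=\sum_y\mu^y_{uv}\chi'_y$, a finite sum with $\sum_y\mu^y_{uv}=0$. For fixed $y$, the function $\mu^y$ is a cocycle on $\Omega\setminus\{y\}$, so $\mu^y_{uv}=\lambda^y_u-\lambda^y_v$ there. Fix $o\in\Omega$ and normalize $\lambda^y_o=0$ for $y\neq o$. For each $u$, only finitely many $\lambda^y_u$ are then nonzero. Define $\lambda^u_u$ by $\sum_y\lambda^y_u=0$, and put $\lambda_u=\sum_y\lambda^y_u\chi'_y$. Then $\mu_{uv}-\lambda_u+\lambda_v\in F\alpha_{uv}$. So we may assume that $c(\h,\ga)=0$.

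\emph{Step 3: the restriction to $\fr r\times\fr r$.} Now $c$ is $\h$-invariant. By \eqref{koszul} with $j=0$,
$$c(a,b)_{uv}=\sum_{w\neq u,v}\gamma_{uwv}(a_{uw}b_{wv}-b_{uw}a_{wv}),\qquad u\neq v.$$
For distinct $u,w,y,v$, choose homogeneous elements of $\fr r$ which agree with the matrix units at $(u,w)$, $(w,y)$, $(y,v)$ on a large finite part of $\Omega$. The $(u,v)$ entry of the cocycle identity reads $\gamma_{wyv}-\gamma_{uyv}+\gamma_{uwv}-\gamma_{uwy}=0$. So $\gamma$ is the simplicial coboundary of some $\gamma_{uv}$. After subtracting the coboundary of $a\mapsto(\gamma_{uv}a_{uv})$, the cocycle $c$ is diagonal.

The cocycle identity now says that the $2$-form $c_{uu}-c_{vv}$ is divisible by each of the $1$-forms $a_{uv}$ and $a_{vu}$. So it is a multiple of $a_{uv}\wedge a_{vu}$. Summing around a triangle $u,v,w$, and using linear independence, shows that it is zero.
\end{proof}

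\begin{theorem}\label{H3}
We have $\dim H^3(\ga)^G\leq2$.
\end{theorem}

\begin{proof}
The cochain spaces are products of locally finite $G\times\slt$-modules, and $\slt$ acts trivially on cohomology. So we may work with invariant cochains.

We first show that $\dim H^2(\ga,\ga)^G\leq1$. Let $c$ be a $G$-invariant cocycle. By Whitehead's lemmas we may assume that $c(\slt,\ga)=0$. Then $\slt$ is a subalgebra of the corresponding deformation $\tilde\ga$ over the dual numbers, and acts on it locally finitely. By Proposition \ref{scalar}, $\bV$ deforms to a projective representation of $\tilde\ga$. Let $\tilde B$ be the algebra of elements of $\mathcal E$ over the dual numbers which are finite for the deformed adjoint action of $\slt$. It contains the image of $\tilde\ga$.

The algebra $B$ is generated by $\ga$. Indeed, the Casimir elements of the $\slt^{(i)}$ give the block idempotents, and spins $0$ and $1$ then give $\End V_i\otimes\slt$. So by Lemma \ref{fin}, $\tilde B$ is a flat first-order deformation of $B$. Hence $c$ is cohomologous over $B$, up to a scalar cocycle, to the antisymmetrization of a Hochschild cocycle. Projecting $B$ to $\ga$ along the self-adjoint elements, we see that $[c]$ lies in the image of a fixed linear map $HH^2(B)\to H^2(\ga,\ga)$. By Lemma \ref{gen}, $B$ is Morita equivalent to $B^{tt}$. Every central quotient of $U(\slt)$ has one-dimensional $HH^2$ \cite[Theorem 1.2]{FSS}. This proves the claim.

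An invariant $3$-cocycle has the form $(c(a_1,a_2)|a_3)$, where $c$ is a $2$-cocycle with values in $\ga$. Suppose that $c$ is the coboundary of an invariant map $T$. The skew-adjoint part of $T$ contributes a coboundary, so assume that $T$ is self-adjoint. The $3$-cocycle is then $t_1+t_2-t_3$, where $t_1=(Ta_1|[a_2,a_3])$ and $t_2,t_3$ are its cyclic permutations. Cyclic symmetry forces $t_1=t_2=t_3$. So $(Ta|b)$ is an invariant form, and $T$ is scalar by Lemma \ref{gen}. Thus the kernel of $H^3(\ga)^G\to H^2(\ga,\ga)^G$ has dimension at most one.
\end{proof}

\section{Universal $2$-parameter vertex algebra $\WX$}\label{sec:main}

\subsection{Step 1: interpolation}
The lowest weight vectors of $\ga_\nu$ have a basis independent of $\nu$. In any bounded range of weights, it maps to a basis of $\g(U_n)^f$ for large $n$.

\begin{proposition}\label{poly}
For $n=2r+1$, the generators \eqref{gens} of $\cW^\psi(U_n,f_n)$ can be chosen $G$-equivariantly so that each structure constant is a polynomial in $\psi$ and $r$, for all large $r$.
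\end{proposition}

\begin{proof}
Consider functions of $r$ and of finitely many other integer variables. Call such a function \emph{tame} if it is a finite sum of polynomials over $\C[\psi]$ times indicator functions of sets defined by inequalities $y\leq y'+c$. Here $y$ and $y'$ are variables or zero, and $c$ is a constant.

Products of tame functions are tame. So is the sum of a tame function over one variable in a range $0\leq y\leq r+c$. To see this, split into cases according to the largest lower bound for $y$, the smallest upper bound, and whether the range is empty. These cases are given by inequalities of the same kind, and in each of them the sum is a polynomial. A tame function of $r$ alone is a polynomial for large $r$.

Use the basis $p^aq^b/a!$ of each $\C^{n_i}$. Every operator $q^a\partial_p^b$ is then a shift with coefficient $1$. Label the basis of $U_n$ by pairs $(\iota,z)$, where $z$ is the eigenvalue of $x$. A basis of $\g(U_n)$ is obtained from the skew-adjoint parts of the matrix units at $((\iota,z),(\kappa,z'))$ with $z+z'\geq0$, omitting redundant ones when $z+z'=0$. Call $(\iota,\kappa,z-z')$ the type and $y=\lfloor(z+z')/2\rfloor$ the position. In bounded degree there are finitely many types, and for each type $y$ runs over an interval from a constant to $r+c$. The sign in the adjoint of a matrix unit depends only on its type. So the structure constants of $\g(U_n)$ in bounded degree are tame. The same then holds for $b$, and for the brackets and the differential on the generators of $C$ of bounded weight.

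On each diagonal of a block of $\End U_n$, the map $\ad f$ is a difference operator. Partial summation from one end is a right inverse. Following it by the projection to $\g(U_n)$ gives a tame, $G$-equivariant right inverse of $\ad f$. So $\pi$ and $H$ are tame.

All generators of $C$ have weight at least $\frac12$. Hence in a fixed weight, the series \eqref{gens}, the Wick formula and the unitriangular change of basis take a number of steps bounded independently of $r$. Each step multiplies tame functions and sums over positions.
\end{proof}

Substitute $r=(\nu-1)/2$. Let $\cW$ be the free $R$-module on the normally ordered monomials in generators $W_a$ of type \eqref{type}, with all products given by these polynomials. Each instance of a vertex algebra axiom is a polynomial identity which holds for all large odd $\nu$, hence identically. This proves Theorem \ref{main}(1).

The algebra $\cW^\psi(U_n,f_n)$ is simple for generic $\psi$ \cite[Theorem 3.6]{CL1}. Equivalently, in each weight the maps to the vacuum line given by the modes have no common kernel. This is an open condition, so $\cW$ is simple.

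\subsection{Step 2: classical limit and weak generation}
The degree bound of Section \ref{sec:W} passes to $\cW$. So the rescaled generators define a quantization $\cW(\nu,\hbar)$ of a Poisson vertex algebra $\cP$ over $\C[\nu]$. The Virasoro element of a classical $\cW$-algebra is $\pm W_f$ plus a quadratic expression in the currents. That expression is fixed by requiring the currents to have weight one, which involves dividing only by their levels $\nu_i$. Hence $\cP$ has a Virasoro element over $R_0=\C[\nu,(\nu_0\cdots\nu_t)^{-1}]$. Its wedge algebra over $R_0$ is $\ga_\nu$ with the trace form, because each structure constant of either agrees with that of $\g(U_n)$ at all large odd $\nu=n$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Over the fraction field of $R$, the claim follows from Lemma \ref{gen} and the generation principle. So any finite set of generators is obtained after inverting one polynomial. It remains to show that over $R[\psi^{-1}]$, every generator of large weight is generated by fields of lower weight.

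Let $Z$ be the span of the derivatives and the normally ordered products of fields of positive weight. Write $\equiv$ for congruence modulo $Z$. Leading terms in $C$ give $(W_a)_{(0)}W_b\equiv W_{[a,b]}$. For large $l$, the lowest weight vectors of spin $l$ form the degree $2l$ part of a $\Z/4$-grading of $\fr{gl}_m$, and their bracket is the matrix commutator. Since $\fr{sl}_m$ is perfect, the traceless ones are sums of brackets of elements of lower spin.

This leaves $T_l=W_{f^l}$ for odd $l$. As $f^l$ is central in $\g^f$, we have $a_{(0)}T_l\in Z$ for all $a$. The formula for the modes of a normally ordered product then gives $Z_{(1)}T_l\subset Z$. So the class of $(T_3)_{(1)}T_l$ depends only on the classes of $T_3$ and $T_l$. It has degree at most one in $\psi$. Its coefficient of $\psi$ is given by the top component of the commutator of spins $3$ and $l$ in $U(\slt)$. That component is the Poisson bracket of symbols, which is nonzero and independent of $\nu$.

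At $\psi=0$, the Feigin-Frenkel center \cite{FF} gives a central element of $\cW^0(U_n,f_n)$ whose symbol is the restriction of $\tr A^4$ to the Slodowy slice; see \cite{Ar2}. A multiple of it is congruent to $T_3$, so our class vanishes at $\psi=0$. Therefore $(T_3)_{(1)}T_l\equiv\gamma_l\,\psi\,T_{l+2}$ with $\gamma_l\in\C^\times$.
\end{proof}

\subsection{Step 3: rigidity}\label{sec:rigid}
Consider a $G$-equivariant quantization whose wedge algebra is $\ga_\nu$, with $u$ times the trace form. Assume that $u$ and the $\nu_i$ are units. Let $k_i$ be the level of the currents $\fr k_i$ for the form $\frac12\tr_{V_i}$, where an abelian current is normalized by its charges.

The $G$-invariant fields of weight two which commute with the currents form a commutative algebra of rank $t+1$ under $\frac1{2\hbar}a_{(1)}b$. Modulo $\hbar$ it is a product of $t+1$ copies of the base ring, corresponding to the $\slt^{(i)}$. By Hensel's lemma its primitive idempotents lift uniquely to idempotents $\ell_i$. Let $c_i$ be the central charge of the sum of $\hbar^{-1}\ell_i$ and the Sugawara vector of $\fr k_i$. Modulo $\hbar$,
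$$\hbar k_i\equiv u\nu_i,\qquad\hbar c_i\equiv-\tfrac12um_i\nu_i(\nu_i^2-1).$$
The \emph{invariants} of the quantization are $(c_0,c_1)$ if $t\geq1$, and $(c_0,k_0)$ if $t=0$. The ratio of their leading terms is a nonconstant function of $\nu$. So the Jacobian of the leading terms with respect to $(u,\nu)$ is nonzero for transcendental $\nu$.

\begin{theorem}\label{rigid}
Let $F\supset\C$ be algebraically closed, $\nu\in F$ transcendental, and $u\in F^\times$. Let $\cV$ be a $G$-equivariant quantization of any Poisson vertex algebra whose wedge algebra is $\ga_\nu$, with $u$ times the trace form. Then $\cV\cong\cW(\tilde\nu,\tilde\hbar)$ for some $\tilde\nu=\nu+O(\hbar)$ and $\tilde\hbar=\hbar/u+O(\hbar^2)$. These series are determined by the invariants of $\cV$.
\end{theorem}

\begin{proof}
Rescale $\hbar$ so that $u=1$. By Proposition \ref{def}(2), $\cV$ quantizes the specialization $\cP_\nu$ of $\cP$. By Proposition \ref{def}(1) and Theorem \ref{H3}, $\dim\Def(\cP_\nu)^G\leq2$. Since the Jacobian is nonzero, varying $\nu$ and rescaling the bracket are independent deformations. So Lemma \ref{versal} applies. The same Jacobian gives the last claim.
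\end{proof}

\section{One-parameter quotients of $\WX$}\label{sec:quot}

We prove Theorem \ref{main}(3). Fix $n$ as in that statement. Let $\cR=\C[[\hbar,\tau]]$, with maximal ideal $\fr n$. The variable $\tau$ stands for $\hbar s$. An element of $\cR$ which vanishes at $\tau=\hbar s$ for infinitely many $s$ is zero. So identities over $\cR$ can be checked for purely even $E$ of large dimension.

\subsection{Interpolation in the tail}
Consider the complex $C$ for $(U_n\oplus E,f_n)$, with rescaled generators. Under $\mathrm{OSp}(E)$ these are scalars, vectors, or the currents $J^v$ with $v\in\g(E)\subset E\otimes E$. Draw them as vertices with zero, one or two legs. A \emph{diagram} is a symmetrized monomial with all legs joined in pairs. Its components are isolated vertices, chains and loops. The diagrams span the invariants for every $E$ \cite{LZ}. In bounded weight they form a basis for large even $E$. Multiply each diagram by one factor $\hbar$ for each loop, and let $\Lambda_C$ be the free $\cR$-module on the results. We treat diagrams with one free leg in the same way.

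Products are computed by successive contractions, each of which replaces two vertices by their bracket. A contraction contributes $\hbar$ times a polynomial in $\hbar$ and $\tau$, because $b$ has degree at most one in $(\psi,s)$. It reconnects at most two strands, so it creates at most one loop. An empty loop is a factor $\pm s$, and $\hbar s=\tau$. So all products preserve $\Lambda_C$. A contraction between different components creates no loop, and each term of a $\lambda$-bracket contains such a contraction. Hence all brackets are divisible by $\hbar$.

Applied to a vertex, $d$ creates no loop, and $H$ and $\pi$ keep the shape of a diagram. So the construction \eqref{gens} takes place in this lattice. The cohomology $\Lambda_W$ has a basis of weighted diagrams in three kinds of generators: the scalars $W_a$ with $a\in\g(U_n)^f$, vectors $Q^i\in V_i\otimes E$ of weight $\frac12(n_i+1)$, and the currents $\mathsf J$ of $\g(E)$.

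\begin{lemma}\label{coset}
The elements of $\Lambda_W$ killed by all $\mathsf J_{(j)}$, $j\geq1$, form a vertex algebra $\Lambda$ over $\cR$, freely generated of type \eqref{type}. For every $E$, setting $\tau=\hbar s$ and inverting $\hbar^{1/2}$ gives a surjection onto $\cC^\psi(n,E)$. The elements with one free leg killed by these modes form a $\Lambda$-module $\Lambda_1$. Modulo $\hbar$, it is free over $\Lambda/\hbar\Lambda$ on lifts of the $\partial^jQ^i$.
\end{lemma}

\begin{proof}
Let $N=\hbar^{-1}\sum_{j\geq1}\sum_\alpha\mathsf J^\alpha_{(-j)}\mathsf J_{\alpha(j)}$, summed over dual bases of $\g(E)$. Each term of $N$ applied to a diagram involves a contraction with that diagram. The first such contraction cancels $\hbar^{-1}$, and it destroys any loop formed by the two currents in $N$. So $N$ preserves the lattice.

Modulo $\fr n$, a term with further contractions survives only if it has more loops. The other terms are given by the classical formula. So modulo $\fr n$, the operator $N$ multiplies a diagram by the total weight of its factors $\partial^j\mathsf J$, up to diagrams with more loops, or with equally many loops and more vertices. All diagrams in its image contain $\mathsf J$. By Hensel's lemma, each weight space is a direct sum of two $N$-stable summands. On the first, $N$ is invertible. The second has a basis lifting the diagrams without $\mathsf J$.

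For large even $E$ and generic level, the $\cW$-algebra is a sum of Weyl modules for $\g(E)$. By the Sugawara formula, $N$ has eigenvalues $j+O(\hbar)$ at depth $j$ in a Weyl module. So the second summand is killed by all $\mathsf J_{(j)}$, $j\geq1$, and equals $\Lambda$ or $\Lambda_1$. For arbitrary $E$, the coset lies in $\ker N$, and $N$ is invertible on the image of the first summand. This gives the surjectivity.

The connected diagrams without $\mathsf J$ are the $\partial^jW_a$ and the chains $\partial^aQ^i\cdot\partial^bQ^j$. They span a free $\C[\partial]$-module. The chains give generators in each weight $\frac12(n_i+n_j)+1+\Z_{\geq0}$. For $i=j$, these are self-adjoint in even weight and skew-adjoint in odd weight. They are exactly the generators of \eqref{type} missing from $\g(U_n)^f$. Modulo $\fr n$ and diagrams containing $\mathsf J$, the normally ordered product is disjoint union. Both freeness claims follow by Nakayama's lemma.
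\end{proof}

The rescaled conformal vector of the coset lies in $\Lambda$. Indeed, modulo $\fr n$ the product $\frac1{2\hbar}a_{(1)}b$ on $\Lambda[2]^G$ has a unit, the Virasoro element of the classical coset. So multiplication embeds $\Lambda[2]^G$ as a direct summand of its endomorphism algebra. The identity lies in the image for all large $E$, hence over $\cR$. Thus $\Lambda$ is a quantization of $P=\Lambda/\hbar\Lambda$, over $F=\C[[\tau]]$.

\begin{lemma}\label{wedgecoset}
The wedge algebra $\gw$ of $P$ is $\ga_{n-\tau}$, with a unit multiple of the trace form.
\end{lemma}

\begin{proof}
The wedge modes preserve the ideal $P_+$ of elements of positive weight. So $\gw$ acts on $\bV=\Lambda_1/(\hbar,P_+)\Lambda_1$, which has the basis $\partial^jQ^i$. The currents $\mathsf J$ have shifted level $\psi-m$. So the weight of $Q^i$ for the coset is
$$\frac{n_i+1}2-\frac{s-\varepsilon}{2(\psi-m)}\equiv\frac{n_i-\tau+1}2\pmod\hbar.$$
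Modulo $\tau$ these weights are positive. Hence $\bV$ is the sum of Verma modules in (ii), with $\nu=n-\tau$. Lemma \ref{fin} gives an equivariant homomorphism $\rho:\gw\to B$.

At $\tau=0$, the action of $W_a$ on $\bV$ is given by the linear terms of $\{W_{a\,\lambda}Q^j\}$ in the classical $\cW$-algebra of $U_n\oplus E$. By Section \ref{sec:W}, these terms determine the bracket of $\g(U_n)$ with $U_n\otimes E$. So if a block of $a$ is nonzero, the wedge modes of $W_a$ act nontrivially in that block of $\bV$. All the generators in Lemma \ref{gen} survive in $\g(U_n)$, except $\slt^{(t)}$ when $n=1$. In that case its place is taken by the chain $Q^t\cdot Q^t$, which acts nontrivially on $Q^t$ and trivially on the other $Q^i$.

By equivariance, $\rho(\gw)$ therefore contains the $\fr k_i$ and the $\slt^{(i)}$, and also $Y_0$ if $t=0$. For $i\geq1$ the image of $Y_i$ has the form $\{\lambda_iy-\mu_iy^*\}$, where $y$ runs over the lowest spin in block $(i-1,i)$ and $\lambda_i,\mu_i$ are units. Conjugating by block scalars, we may assume that $\lambda_i=\mu_i$. By Lemma \ref{gen} at $\nu=n$ and Nakayama's lemma, $\rho(\gw)\supset\ga_{n-\tau}$. In each spin, $\ga_{n-\tau}$ is a direct summand of $B$ of the same rank as $\gw$. So $\rho$ is an isomorphism onto $\ga_{n-\tau}$. The form is a multiple of the trace form by Lemma \ref{gen}, and it is nonzero at $\tau=0$.
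\end{proof}

\subsection{Truncation curves}
Put $\kappa=n(\psi-m)-s+\varepsilon$.

\begin{lemma}\label{inv}
The invariants of $\Lambda$ are rational functions of $\psi$ and $\kappa$ which depend only on $X,S,M$. The invariants of $\cW$ are the same functions, with $\kappa=\nu(\psi-m)+\eta$.
\end{lemma}

\begin{proof}
We may take $E$ even and large. First let $t=0$. By \cite[Theorem 2.1]{KW}, $k_0=\kappa+\eta$. The $\cW$-algebra has central charge $\dim\g_0-\frac12\dim\g_{1/2}-\frac{12}\psi|\varrho-\psi x|^2$, where $\varrho$ is the Weyl vector \cite{KRW}. Put $y=n\psi-\kappa$ and $y'=n(\psi-m)-\kappa$. Subtracting the central charge of the currents $\mathsf J$ gives, for both parities of $n$,
$$2c_0=m^2n+my'(3n^2-1)+\eta m+(2m-\psi)mn(n^2-1)-\frac{y^3-y}\psi+\frac{y'^3-y'}{\psi-m}.$$
The terms containing $n$ cancel, and
\begin{equation}\label{cc}
c_0=\frac m2(\kappa+\eta)\Big(1-\frac{\kappa(\kappa-\eta)}{\psi(\psi-m)}\Big).
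\end{equation}

In general, apply Lemma \ref{stages} to the blocks $V_i\otimes\C^{n_i}$ in turn. This gives commuting images of $t+1$ rectangular cosets. Their conformal vectors, less the Sugawara vectors of the $\fr k_i$, are $G$-invariant Virasoro fields which commute with all currents. Their linear terms modulo $\hbar$ identify them with the $\hbar^{-1}\ell_i$. So $c_i$ is given by \eqref{cc} with $m,\eta,\psi,\kappa$ replaced by $m_i,\eta_i,\psi_i,\kappa_i$, where $\psi_i=\psi-m_0-\dots-m_{i-1}$ and
$$\kappa_i=n_i\psi_{i+1}-\sum_{j>i}m_jn_j-s+\varepsilon=\kappa+\delta_i\psi_{i+1}-\sum_{j>i}m_j\delta_j.$$
This proves the first claim. The formulas hold over $\cR$, so they also hold for $s=0$. Taking $n$ odd and large gives the second claim.
\end{proof}

For $\Wso$, formula \eqref{cc} gives $c_0-1=-(k-1)(k-\psi)(k+\psi-2)/\psi(\psi-2)$, where $k=\kappa+1$. This reproduces the eight central charges computed in \cite[Section 4]{CKL2}.

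\begin{proof}[Proof of Theorem \ref{main}(3)]
Equation \eqref{curve} defines
$$\hat\nu=n+\frac{(\varepsilon-\eta)\hbar-\tau}{1-m\hbar}\in\cR.$$
By Lemma \ref{inv}, the $\cR$-algebras $\cW(\hat\nu,\hbar)$ and $\Lambda$ have the same invariants. Let $F$ be an algebraic closure of $\C((\tau))$. By Lemma \ref{wedgecoset} and Theorem \ref{rigid}, there is an equivariant isomorphism $\Theta$ between them over $F[[\hbar]]$.

We claim that $\Theta$ is defined over $\cR$. It matches the idempotents $\ell_i$, which are defined over $\cR$ on both sides. Each $\fr k_i$, and each $Y_i$ with $i\geq1$, is an irreducible $G$-module which occurs once in its weight. For $t=0$, the same holds for $Y_0$ among the fields which are primary for the currents. So $\Theta$ acts on each of these spaces by a scalar. On both sides their norms $\hbar^{-1}a_{(2\Delta-1)}b$ are unimodular over $\cR$, because these spaces survive in $\g(U_n)$. The square of each scalar is thus a unit of $\cR$, and so is the scalar. By Lemma \ref{gen} at $\nu=n$ and the generation principle, these fields and the $\ell_i$ generate both algebras over $\cR$. Hence $\cW(\hat\nu,\hbar)\cong\Lambda$.

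Set $\tau=\hbar s$. Lemma \ref{coset} gives the required surjection over $\C((\hbar^{1/2}))$. Both algebras are weakly generated by finitely many fields, so the surjections between them form a variety over $\C(\psi)$. It is nonempty, so it has a point over $\overline{\C(\psi)}$.
\end{proof}

\section{$\WX$ as a glueing, and its uniqueness}\label{sec:glue}

Let $\mathbb F$ be an algebraic closure of $\C((\hbar))$. Choose a nonprincipal ultrafilter on an infinite set of integers $n\geq2$, and let $\mathbb K$ be the ultrapower of $\mathbb F$. Ultraproducts of vertex algebras are taken weight by weight.

\begin{lemma}\label{ultra}
Let $\cV$ be a vertex algebra with finitely generated weight spaces over a finitely generated $\C$-domain $R'$ of dimension two. Let $p_n:R'\to\mathbb F$ be homomorphisms with image not contained in $\C$, and let $\cV_n$ be the simple graded quotient of $\cV\otimes_{p_n}\mathbb F$. Suppose that the quotient map is injective in weights at most $n$, and that no graded character occurs for infinitely many $\cV_n$. Then $p=(p_n):R'\to\mathbb K$ is injective, and $\cV\otimes_p\mathbb K$ is the ultraproduct of the $\cV_n$.
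\end{lemma}

\begin{proof}
Ultraproducts commute with base change of finitely presented modules, which gives the second claim. If $p$ killed a nonzero element, infinitely many $p_n$ would be generic points of one irreducible curve. The corresponding $\cV_n$ would all have the character of the simple quotient along that curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(5)]
Use the set of those $n$ for which $\cW^\psi(U_n,f_n)$ is a quotient of $\cV$. These algebras are simple and have distinct characters. By part (3) they are also quotients of $\cW$. They are freely generated, and contain all generators of \eqref{type} of weight at most $n$. So both quotient maps are injective in those weights. By Lemma \ref{ultra}, $R'$ and $R$ embed in $\mathbb K$, and both $\cV\otimes\mathbb K$ and $\cW\otimes\mathbb K$ are the ultraproduct of the $\cW^\psi(U_n,f_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
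Split each orthogonal $V_i$ into lines and each symplectic $V_i$ into planes. For large $n$, apply Lemma \ref{stages} to the resulting summands of $U_n$, in order of decreasing block size. Over $\mathbb F$ this gives a conformal homomorphism
$$\cC_{n,1}\otimes\dots\otimes\cC_{n,r}\to\cW^\psi(U_n,f_n).$$
Each factor is an orbifolded affine coset at a transcendental level, for a nilpotent with one or two Jordan blocks of size at least $n$ and a tail. For a line it is a simple $1$-parameter quotient of $\Wev$ \cite{KL,CL2}. For a plane it is a simple $1$-parameter quotient of $\Wsp$ \cite{CKL1}. In particular the homomorphism is injective.

These quotients are proper, and they have no relations in weight at most $n$. So for fixed $j$, no character occurs for infinitely many $\cC_{n,j}$. By Lemma \ref{ultra}, the ultraproduct of the $\cC_{n,j}$ is $\Wev$ or $\Wsp$ over $\mathbb K$, with algebraically independent parameters. The ultraproduct of the right side is $\cW\otimes\mathbb K$. The ultraproduct of the maps is the required conformal embedding.
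\end{proof}

\end{document}
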